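\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\p{\partial}
\def\ov{\overline}
\def\wt{\widetilde}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\begin{document}

\title{\bf The Bishop invariant and the sharp smoothness of a Levi-flat hull}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the smoothness of the Levi-flat hypersurface bounded by a smooth graph over the boundary of a strictly pseudoconvex ball in $\C\times\R$. No condition is imposed on the complex tangents, which may be parabolic and non-isolated. If none of them is hyperbolic, the hypersurface is $C^\infty$ up to the boundary. Otherwise, let $\lambda$ be the largest Bishop invariant and put $\kappa=\pi/\arccos(1/2\lambda)>2$. For every $s<\kappa$, the hypersurface is $C^s$ away from the complex tangents and $C^{s/2}$ up to them. Neither exponent can be raised, for any configuration of complex tangents that contains a hyperbolic point. In particular, one hyperbolic point on the boundary limits the smoothness of the hull in its interior.
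\end{abstract}

\section{Introduction and statements of main results}

Near a non-degenerate complex tangent, a real surface in $\C^2$ has Bishop's form
\[
w=z\ov z+\lambda(z^2+\ov z^2)+O(|z|^3).
\]
The point is elliptic, parabolic or hyperbolic according as $\lambda<1/2$, $\lambda=1/2$ or $\lambda>1/2$. Bishop [Bis] attached a family of discs to the surface at an elliptic point, and asked how regular the resulting hull is. The local problem at an elliptic point has a complete answer. Kenig--Webster [KW] proved that the hull of a smooth surface is smooth up to the boundary. Real analyticity was proved by Moser--Webster [MW] for $\lambda\ne0$, and by Huang--Krantz [HK] for $\lambda=0$, in answer to Moser [Mos]. The latter theorem underlies the classification of surfaces with $\lambda=0$ by Huang--Yin [HY]. See [GK] for finitely smooth surfaces and [FHYZ] for higher dimensions.

Much less is known about the regularity of the hull of a closed surface. Bedford--Gaveau [BG] obtained smooth fillings of graphs with two elliptic points and no other complex tangent. Bedford--Klingenberg [BK] and Kruzhilin [Kr] filled generic spheres in strictly pseudoconvex boundaries, allowing hyperbolic points. Local hulls at isolated parabolic points were studied in [Wi] and [Jo]. For graphs with arbitrary complex tangents, existence is due to Slodkowski--Tomassini [ST], Shcherbina [Sh] and Chirka--Shcherbina [CS]. To our knowledge, the best published regularity for arbitrary smooth data is the Lipschitz bound of [ST]. The smoothness theorem of [CLM] requires non-zero Levi curvature and does not apply. In this paper we find the exact order of smoothness.

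We use coordinates $(z,w)$ with $z=x+iy$ and $u=\Re w$. Let $G\subset\C_z\times\R_u$ be a smoothly bounded domain whose closure is diffeomorphic to a closed ball, and assume that $G\times i\R$ is strictly pseudoconvex. We write $G=\{\rho>0\}$, where $d\rho\neq0$ on $\p G$ and $-\rho(z,\Re w)$ is strictly plurisubharmonic near $\ov G\times i\R$. For a real function $g\in C^\infty(\p G)$, let
\[
M=\{(z,u+ig(z,u)):(z,u)\in\p G\}.
\]
We start from the following theorem of [CS], proved in [Sh] for strictly convex $G$.

\begin{theoremA}
The hull of $M$ with respect to the functions holomorphic in $G\times i\R$ and continuous on its closure is the graph $\Im w=v(z,u)$ of a function $v\in C(\ov G)$ with $v|_{\p G}=g$. Over $G$, this graph is locally foliated by complex curves. It is there a disjoint union of graphs $w=f(z)$ of holomorphic functions on simply connected domains of $\C$.
\end{theoremA}

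Let $K\subset\p G$ be the compact set over which $M$ has complex tangents. Strict pseudoconvexity makes the Bishop invariant $\lambda(p)$ finite and continuous on $K$. Define
\begin{equation}\label{kappa}
\kappa(\lambda)=\begin{cases}\infty,&\lambda\le 1/2,\\ \pi/\arccos\frac1{2\lambda},&\lambda>1/2,\end{cases}
\qquad \kappa=\min_{p\in K}\kappa(\lambda(p))\in(2,\infty].
\end{equation}
We write $C^s$ for the usual local H\"older classes. Our main results are the following.

\begin{theorem}\label{main}
For every $g\in C^\infty(\p G)$ and every $0<s<\kappa$,
\[
v\in C^s(\ov G\setminus K)\cap C^{s/2}(\ov G).
\]
In particular, if $M$ has no hyperbolic point, then $v\in C^\infty(\ov G)$.
\end{theorem}

\begin{theorem}\label{sharp}
Suppose that $M$ has a hyperbolic point. Then there are $h\in C^\infty(\p G)$, vanishing near $K$, and $\epsilon_0>0$ with the following property. For $0\le\epsilon<\epsilon_0$, the data $g+\epsilon h$ have the same $K$ and $\kappa$ as $g$. Except for at most two values of $\epsilon$, the corresponding solutions satisfy
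\[
v_\epsilon\notin C^s(G)\quad\text{and}\quad v_\epsilon\notin C^{s/2}(\ov G)\qquad\text{for every }s>\kappa .
\]
\end{theorem}

\begin{corollary}\label{cor}
(a) The hull is $C^\infty$ for all nearby data that agree with $g$ near $K$ if and only if $M$ has no hyperbolic point.

(b) On the unit ball of $\C\times\R$, every number in $(2,\infty)$ is the exact order of interior smoothness of $v$ for some smooth $g$. Thus $v$ is always $C^{2,\alpha}$ in $G$ for some $\alpha>0$, but no $\alpha$ works for all $g$.
\end{corollary}

Theorem \ref{main} does not require $K$ to be finite, and the smoothness of $v$ at parabolic points is part of its conclusion. We do not decide the endpoint $s=\kappa$, and we do not treat spheres that are not graphs.

The exponent has a simple meaning. At a hyperbolic point, two leaves have corners of angle $\pi/\kappa(\lambda)$. The neighboring leaves on one side join them through a neck of width $\sqrt\tau$, where $\tau$ is the distance between leaves. A harmonic function loses a factor $\tau^{\kappa/2}$ on entering the neck and the same factor on leaving it.

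The proof uses a single weight $d$, which measures the distance to $K$ by the size of the equations defining $K$. Section 2 constructs approximate solutions and barriers in terms of this weight. Section 3 gives scale-invariant estimates along the leaves, and Section 4 differentiates across them. Section 5 proves sharpness.

Several ingredients are classical. Flattening to high order before estimating is the strategy of [KW]. Weighted estimates in sectors go back to Kondrat'ev [Ko], and finite smoothness at characteristic boundary points was found for linear equations by Kohn--Nirenberg [KN]. The Lipschitz estimate, reproved in Lemma \ref{lip}, is known. Lemma \ref{small} uses the non-degeneracy argument of Caffarelli [Caf].

\section{Approximate solutions and a barrier on the quadric}

Extend $g$ smoothly to $\ov G$. For $b\in\C$, put
\[
\Lambda_bF=F_{z\ov z}+bF_{u\ov z}+\ov bF_{uz}+|b|^2F_{uu}.
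\]
By our choice of $\rho$, we have $\Lambda_b\rho\le-c<0$ for all $b$, and $\rho_{uu}<0$. Set
\[
b_g=\frac{ig_z}{1-ig_u},\qquad Z_g=\p_z+b_g\p_u,\qquad \cL g=\Lambda_{b_g}g .
\]
The vector $(1,2b_g)$ spans the complex tangent of the graph of $g$, and $\cL g=0$ is the Levi-flat equation. For real $h$ and $F$, direct computation gives
\begin{gather}
b_{g+h}-b_g=\frac{iZ_gh}{1-ig_u-ih_u},\label{db}\\
\Lambda_bF-\Lambda_{b_g}F=2\Re\{(b-b_g)\ov Z_gF_u\}+|b-b_g|^2F_{uu},\label{dL}\\
Z_g\ov Z_g=\Lambda_{b_g}+(Z_g\ov b_g)\p_u,\qquad Z_g\ov b_g=\frac{-i\cL g}{1+ig_u}.\label{ZZ}
\end{gather}
Put $\varphi_g=\arctan g_u$. Differentiating $\ov Z_g(u+ig)=0$ in $u$ gives $\ov Z_g\log(1+ig_u)=-\p_u\ov b_g$. Applying $Z_g$ and taking imaginary parts, we get
\begin{equation}\label{phig}
\Lambda_{b_g}\varphi_g=-\Im\{\p_u(Z_g\ov b_g)+(Z_g\ov b_g)\,\p_u\log(1+ig_u)\}.
\end{equation}

Define
\[
\sigma=Z_g\rho,\qquad \sigma^*=(1-ig_u)\sigma=\rho_z+i(g_z\rho_u-g_u\rho_z),\qquad d=(\rho+|\sigma|^2)^{1/2}.
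\]
Then $K=\{d=0\}$, and $\rho_u\ne0$ on $K$. Let $I^m\subset C^\infty(\ov G)$ be the ideal generated by the monomials $\rho^k\sigma^j\ov\sigma^l$ of weight $2k+j+l\ge m$. For $m\le0$ it is the whole ring. Since $\sigma^*|_{\p G}$ does not depend on the extension of $g$, neither do these ideals. We have
\[
Z_gI^m\subset I^{m-1},\qquad \ov Z_gI^m\subset I^{m-1},\qquad \p_uI^m\subset I^{m-2}.
\]

Replacing $g$ by $g-\rho\,\cL g/\Lambda_{b_g}\rho$ and using (\ref{db}) and (\ref{dL}), we may assume that $\cL g\in I^1$. Put $A=-\Lambda_{b_g}\rho>0$ and $B=Z_g\sigma$. By (\ref{ZZ}),
\begin{equation}\label{AB}
Z_g\rho=\sigma,\qquad Z_g\sigma=B,\qquad \ov Z_g\sigma\equiv-A \pmod{I^1}.
\end{equation}

Let $p\in K$, with $z(p)=0$. The Levi form of the graph of $g$ vanishes over $p$, so some curve $w=f(z)$ is tangent to that graph to second order. Along this curve, $\rho=\Re(Bz^2)-A|z|^2+O(|z|^3)$. In the coordinates $z$ and $w'=\mathrm{const}\cdot(w-f(z))$, the surface $M$ is therefore $w'=A|z|^2-\Re(Bz^2)+O(|z|^3)$. Hence
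\[
\lambda=|B|/2A\quad\text{on }K.
\]

Now regard $(\rho,\sigma)$ as independent variables on $\Pi=([0,\infty)\times\C)\setminus\{0\}$, and $A>0$, $B$ as constants. The model for (\ref{AB}) is
\[
\cD=\sigma\p_\rho+B\p_\sigma-A\p_{\ov\sigma}.
\]
It commutes with $\ov\cD$. Thus $4\cD\ov\cD=X^2+Y^2$, where $2\cD=X-iY$ with $X,Y$ real.

\begin{lemma}\label{model}
If $|\nu|<\kappa(|B|/2A)$, there is a smooth positive function $W$ on $\Pi$ such that $W(r^2\rho,r\sigma)=r^\nu W(\rho,\sigma)$ for $r>0$, and $\cD\ov\cD W<0$.
\end{lemma}

\begin{proof}
After a rotation, $B\ge0$. When $B\ne A$, introduce coordinates $(z,t)$ by
\begin{equation}\label{Q}
\rho=t+Q(z),\qquad \sigma=Bz-A\ov z,\qquad Q(z)=B\Re z^2-A|z|^2 .
\end{equation}
Then $\cD=\p_z$.

If $B<A$, then $t>0$ on $\Pi$, and $W=t^{\nu/2-1}(t+\rho)$ works.

If $B=A$, write $\sigma=\sigma_1+i\sigma_2$. Then $X\rho=2\sigma_1$, $Y\rho=-2\sigma_2$, $X\sigma=0$ and $Y\sigma=2iA$. Put
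\[
N=\rho+\sigma_2^2/2A+a\sigma_1^2,\qquad W=N^{\nu/2-1}(N+\rho).
\]
We have $YN=0$ and $XN=2\sigma_1$. Hence $Y^2W=-4AN^{\nu/2-1}$ and $|X^2W|\le C_\nu a^{-1}N^{\nu/2-1}$. It suffices to take $a$ large.

If $B>A$, let $\theta=\arccos(A/B)$. After multiplying $t$ by a positive constant, $\Pi$ is given by
\[
y^2/\sin^2(\theta/2)-x^2/\cos^2(\theta/2)\le t,\qquad (z,t)\neq0 .
\]
Choose $\gamma$ with $\max(1,|\nu|)<\gamma<\pi/\theta$. Let $\vartheta$ be the angle between $z$ and the real axis. For small $\epsilon$, the function
\[
W_1=|z|^\nu\cos\gamma\vartheta
\]
is positive and strictly superharmonic in $z$ on $\Pi\cap\{t\le2\epsilon|z|^2\}$. For $t>0$, write $z=\sqrt t\sinh(\xi+i\vartheta')$ with $|\vartheta'|\le\theta/2$, and put
\[
W_2=t^{\nu/2}(\cosh\xi)^\nu\cos\gamma\vartheta' .
\]
This is also positive and strictly superharmonic, since $\nu^2\tanh^2\xi+\nu\cosh^{-2}\xi<\gamma^2$. As $t\to0^+$, it tends to $W_1$ on $|z|=1$, together with its $z$-derivatives. Join $W_1$ to $W_2$ on $\epsilon\le t/|z|^2\le2\epsilon$ by a fixed cut-off function of $t/(\epsilon|z|^2)$. The $z$-derivatives of this cut-off on $|z|=1$ are bounded independently of $\epsilon$. So the strict inequality persists when $\epsilon$ is small.
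\end{proof}

\begin{lemma}\label{approx}
For $2<\mu<\kappa$, the extension $g$ can be chosen so that $\cL g\in I^{n-1}$ for an integer $n\ge\mu-1$. Then $\Lambda_{b_g}\varphi_g\in I^{n-3}$.
\end{lemma}

\begin{proof}
Suppose that $\cL g\in I^{m-2}$, where $3\le m<\kappa$. We improve this to $I^{m-1}$.

Freeze $A,B$ at a point of $K$. We claim that $P\mapsto\cD\ov\cD(\rho P)$ is injective on real weighted homogeneous polynomials of weight $m-2$. Take $W$ from Lemma \ref{model} with $\nu=m$. If $P\neq0$ is in the kernel, then after a change of sign $\rho P/W$ has a positive maximum $c$ on $\Pi$. It is attained where $\rho>0$. There $\rho P-cW$ has a local maximum, although $\cD\ov\cD(\rho P-cW)>0$. This proves the claim.

The map is thus invertible near $K$, with smooth inverse. Modulo $I^{m-1}$, the function $\cL g$ is a real polynomial of weight $m-2$ in $\rho,\sigma,\ov\sigma$ with smooth coefficients. Invert the map on this polynomial and cut off away from $K$. By (\ref{AB}) and the chain rule, this gives a real $h\in\rho I^{m-2}$ with
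\[
\Lambda_{b_g}h\equiv-\cL g\pmod{I^{m-1}}.
\]
By (\ref{db}), $b_{g+h}-b_g\in I^{m-1}$. By (\ref{dL}) and the inequality $2m-4\ge m-1$, we get $\cL(g+h)\in I^{m-1}$.

Continue up to the largest integer $m=n<\mu$. The last assertion follows from (\ref{ZZ}) and (\ref{phig}).
\end{proof}

\section{Estimates along the leaves}

Fix $\mu\in(2,\kappa)$ and an extension $g$ as in Lemma \ref{approx}. Put
\[
V=v-g,\qquad \eta=\min(1,\mu-2).
\]
The constants $c,C$ below never depend on the leaf. We write $a\approx a'$ for $ca\le a'\le Ca$.

\begin{lemma}\label{lip}
(a) Let $v_1,v_2$ be continuous on the closure of a bounded open set $O\subset\C\times\R$. Suppose that each graph contains a germ of complex curve through each of its points over $O$. Then $v_1-v_2$ attains its maximum on $\p O$.

(b) We have $|V|\le C\rho$, and $v$ is Lipschitz on $\ov G$.
\end{lemma}

\begin{proof}
(a) Add a constant to make the maximum zero, and suppose it is not attained on $\p O$. At a contact point of the graphs, the two curves coincide. Otherwise their intersection would persist when the second curve is translated by $(0,i\epsilon)$, giving a point where $v_1>v_2$. So the contact set is compact and contains a complex curve through each of its points. This is impossible at a maximum of $|z|^2+|w|^2$.

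(b) For large $C$, the functions $\pm(\Im w-g)-C\rho$ are strictly plurisubharmonic. Their maxima on the graph of $v$ are therefore attained on $M$, where they vanish. Hence $|V|\le C\rho$, and $|v(P)-v(P')|\le C|P-P'|$ whenever $P'\in\p G$. Now apply (a) to $v$ and its translates.
\end{proof}

The argument in (a) also shows that two complex curves in the graph of $v$ coincide near any common point. So the discs of Theorem A are the leaves of the foliation. The Lipschitz bound gives $|f'|\le C$ on each leaf, and a leaf can be continued along a path in $\C$ as long as $\rho(z,\Re f(z))$ stays positive. By normal families, leaves depend continuously on a point of $G$.

We identify a leaf $L$ with its domain $D\subset\C$, and with the set $\{(z,\Re f(z)):z\in D\}\subset G$. A function $F$ on $G$ restricts to $F(z,\Re f(z))$, and $\nabla,\Delta$ denote derivatives of this restriction. Put $b=f'/2$ and $Z=\p_z+b\p_u$. Then $Z$ is $\p/\p z$ along the leaves, and $\frac14\Delta F=Z\ov ZF=\Lambda_bF$ for $F\in C^2(G)$. From $V=\Im f-g$ we get
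\begin{gather}
ZV=-i(1-ig_u)(b-b_g),\qquad Z\ov ZV=-\Lambda_bg,\label{ZV}\\
\sigma^*=(1-ig_u)Z\rho-i\rho_uZV.\label{sig}
\end{gather}
In particular, $|\Delta V|\le C$ and $-C\le\Delta\rho\le-c$. Write $\delta(z)=\operatorname{dist}(z,\p D)$.

\begin{lemma}\label{grad}
On each leaf,
\[
\delta\le Cd,\qquad \rho\approx\delta d,\qquad |\nabla\rho|+|\nabla V|\le Cd,\qquad |\nabla d|\le C.
\]
If $z_1\in\p D$ is a nearest point to $z_0\in D$, and $\mathbf n=(z_0-z_1)/|z_0-z_1|$, then
\[
\Re(\sigma^*(z_1)\mathbf n)\ge c|\sigma^*(z_1)|.
\]
Here values at $z_1$ are limits along the segment from $z_0$.
\end{lemma}

\begin{proof}
We work on the disc with center $z_0$ and radius $\delta=\delta(z_0)$. Since $\rho\ge0$ and $\Delta\rho\le-c$, we have $\delta^2\le C\rho(z_0)$.

Let $U$ be $\rho$ or $C\rho+V$. It is non-negative and Lipschitz, and it vanishes at $z_1$. Write $U=U_1+U_2$, where $U_1\geq0$ is harmonic and $U_2$ vanishes on the circle. Then $U_2$ is $C^1$ on the closed disc, with $|U_2|\le C\delta^2$ and $|\nabla U_2|\le C\delta$. Also $U_1\le C|z-z_1|$. By the Herglotz formula, $\nabla U_1$ has a radial limit at $z_1$, which is a multiple of $\mathbf n$. By Harnack's inequality, the multiple is at least $cU_1(z_0)/\delta$.

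Thus $\nabla\rho\to a\mathbf n$ and $\nabla V\to a'\mathbf n$, where $|a'|\le Ca$ and $a\ge c\rho(z_0)/\delta-C\delta$. By (\ref{sig}),
\[
2\sigma^*(z_1)\mathbf n=a-i(g_ua+\rho_ua').
\]
This proves the last assertion and gives $a\le2|\sigma^*(z_1)|\le Cd(z_0)$. Hence $\rho(z_0)\le C\delta d(z_0)$.

The gradient estimate for non-negative functions with bounded Laplacian gives
\[
|\nabla\rho|+|\nabla V|\le C(\rho/\delta+\delta)\le C\rho/\delta\le Cd
\]
at $z_0$. With (\ref{sig}) and $\delta^2\le C\rho$, it also gives $d\le C\rho/\delta$. The bound on $\nabla d$ follows from $d^2=\rho+|\sigma|^2$.
\end{proof}

\begin{lemma}\label{box}
There is $\epsilon_1>0$ with the following property. Let $z_0\in D$, $d_0=d(z_0)$, and suppose that $\delta(z_0)\le\epsilon_1d_0$. Rotate the plane so that $\ov{\sigma^*(z_0)}$ points in the direction of increasing $y$. Then $z_0$ lies in a region
\[
\{|x-x_0|<cd_0,\ \Gamma(x)<y<y_0+c'd_0\}\subset D,
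\]
whose bottom $y=\Gamma(x)$ lies in $\p D$. On this region $d\approx d_0$, $\p\delta/\p y\ge c$ almost everywhere, and
\[
|\Gamma^{(j)}|\le C_jd_0^{1-j}\quad(j\ge1),\qquad |\nabla^jV|\le C_jd_0^{2-j}\quad(j\ge0).
\]
\end{lemma}

\begin{proof}
Since $\rho\approx\delta d$, we have $|\sigma^*(z_0)|\approx d_0$ when $\epsilon_1$ is small. Within a small multiple of $d_0$ from $z_0$, measured by paths in $D$, the function $\sigma^*$ is close to $\sigma^*(z_0)$ relative to $d_0$. By Lemma \ref{grad}, all the vectors $\mathbf n$ there have $y$-component at least $c$. So $\delta$ increases at a rate at least $c$ on upward lines.

Go up from $z_0$ by $r$, a small multiple of $d_0$. We reach a horizontal segment in $D$ of length $cr$. From each of its points, go down until $\p D$ is reached. This takes a length at most $Cr$ and defines $\Gamma$. The disc with center $(x,y)$ and radius $c(y-\Gamma(x))$ lies in $D$, so $\Gamma$ is uniformly Lipschitz. The function $f$ is Lipschitz on this region, and its graph over the bottom lies in $M$.

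Rescale by
\[
z=z_0+d_0z',\qquad w=f(z_0)+2b_g(z_0)(z-z_0)+d_0^2w'.
\]
By (\ref{ZV}) and Lemma \ref{grad}, the rescaled leaf has bounded slope. The defining functions $\rho/d_0^2$ and $(\Im w-g)/d_0^2$ of $M$ have bounded derivatives of every order in $(z',w')$. Their complex Jacobian determinant at the origin has modulus $\approx|\sigma(z_0)|/d_0\approx1$. Thus the rescaled surfaces are uniformly smooth and uniformly totally real near the origin.

Parametrize the rescaled region conformally by a half-disc, with the diameter going to the bottom. The regions are uniform quasidiscs, so these maps are bounded in $W^{1,q}$ for some $q>2$, and their inverses are equicontinuous. We now use the standard boundary estimate for holomorphic curves [MS, Appendix B.4]: holomorphic half-discs that are bounded in $W^{1,q}$, $q>2$, and send the diameter into a smoothly compact family of totally real surfaces, are bounded in every $C^j$ on smaller half-discs.

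The derivative of the conformal map is also bounded below there. Indeed, the pull-back of $\rho/d_0^2$ is positive and superharmonic, and is bounded below at an interior point. It therefore dominates a multiple of the distance to the diameter. Now use $\rho\approx\delta d$ and Koebe's theorem. The estimates follow after shrinking the region and then $\epsilon_1$.
\end{proof}

We call this region the \emph{box} at $z_0$. If $\delta(z_0)>\epsilon_1d_0$, the box is a disc of radius $cd_0$ about $z_0$. The same bounds for $V$ hold there by Cauchy's estimates. When leaves converge at an interior point, the construction above shows that their boxes converge smoothly to the boxes of the limit leaf. The estimates also give
\begin{equation}\label{den}
|Z\rho|^2+\rho\approx d^2 .
\end{equation}

Let $\cS^0_\nu$ be the space of functions $F$ on $G$ whose leafwise derivatives of all orders are continuous on $G$ and satisfy
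\[
|\nabla^jF|\le C_jd^{\nu-j}.
\]
We have $V\in\cS^0_2$ and $b-b_g\in\cS^0_1$, and hence $I^m\subset\cS^0_m$. We write $F\doteq F'$ if $F$ and $F'$ have the same values on the bottom of every box. If $F\in\cS^0_\nu$ and $F\doteq0$, then $|F|\le C\rho d^{\nu-2}$. Below, Schauder estimates are always applied in boxes rescaled to unit size.

\begin{lemma}\label{small}
As $d\to0$, we have $V=o(d^2)$ and $b-b_g=o(d)$.
\end{lemma}

\begin{proof}
Suppose that $a=\limsup_{d\to0}V/\rho>0$, and let $0<\epsilon<a$. Near $K$, the function $U=(a+\epsilon)\rho-V$ is non-negative. Since $\Lambda_bg=O(d)$, it also satisfies $\Delta U\le-ca$ there.

On the box at a point $z_0$ near $K$, consider
\[
U-c_1\rho+c_2|z-z_0|^2 .
\]
Choose $c_2$ small and then $c_1$ small, independently of $\epsilon$ and $z_0$. This function is then superharmonic. It is non-negative on the bottom. It is non-negative on the rest of the boundary too, since there $|z-z_0|\ge cd_0$ and $\rho\le Cd_0^2$. Hence $V\le(a+\epsilon-c_1)\rho$ at $z_0$, which is a contradiction for $\epsilon<c_1$.

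The same argument applies to $-V$. Interpolation in boxes now gives $\nabla V=o(d)$, and we conclude by (\ref{ZV}).
\end{proof}

\begin{lemma}\label{H}
For $|\nu|<\kappa$, there is a smooth function $H_\nu$ on $\ov G\setminus K$ such that, on all leaves,
\[
H_\nu\approx d^\nu,\qquad |\nabla H_\nu|\le Cd^{\nu-1},\qquad \Delta H_\nu\le-cd^{\nu-2}.
\]
\end{lemma}

\begin{proof}
For $p\in K$, take $W_p$ from Lemma \ref{model} with the constants $A(p),B(p)$. By Lemma \ref{small} and (\ref{AB}), as we approach $p$,
\[
Z\rho=\sigma+o(d),\qquad Z\sigma\to B(p),\qquad \ov Z\sigma\to-A(p),\qquad Z\ov Z\rho\to-A(p).
\]
Also $Z\ov Z\sigma$ is bounded. The chain rule gives $Z\ov Z\,W_p(\rho,\sigma)=\cD\ov\cD W_p+o(d^{\nu-2})$. So $W_p(\rho,\sigma)$ has the required properties near $p$.

Patch finitely many of these functions by cut-offs whose sum is $1$ near $K$. The errors in the Laplacian are $O(d^{\nu-1})$. We obtain $W\ge0$ with the required properties near $K$.

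For $\nu\le0$, take $H_\nu=W+C(1+\rho)$ with $C$ large. For $\nu>0$, choose a small $t$ and then a large $C$, so that $CW>2H_0$ on $\{t/2\le d\le t\}$. Put $H_\nu=H_0$ for $d\ge t$, and $H_\nu=H_0\Theta(CW/H_0)$ for $d<t$. Here $\Theta$ is a smooth concave non-decreasing function, equal to the identity near $0$ and to $1$ on $[2,\infty)$. Concavity preserves the differential inequality.
\end{proof}

\begin{proposition}\label{leafwise}
$V\in\cS^0_\mu$.
\end{proposition}

\begin{proof}
By (\ref{ZV}) and (\ref{dL}), we have $\Delta V+\beta\cdot\nabla V=-4\cL g$, with $\beta\in\cS^0_0$ and $\cL g\in\cS^0_{\mu-2}$. For small $t$ and large $C$, the functions $\pm V-CH_\mu$ are subsolutions of $\Delta+\beta\cdot\nabla$ on $\{d<t\}$. They are negative on $\{d=t\}$, and have non-positive upper limits as $\rho\to0$. The maximum principle on each leaf gives $|V|\le Cd^\mu$. The Schauder estimates finish the proof.
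\end{proof}

\section{Estimates across the leaves and the proof of Theorem \ref{main}}

Put $T=\p_u$, and define recursively
\[
\cS^m_\nu=\{F\in\cS^0_\nu:\ TF\text{ exists and lies in }\cS^{m-1}_{\nu-2}\}.
\]
Weights add under multiplication, and $I^j\subset\cS^m_j$ for all $m$. Define also
\[
RF=\rho_u\frac{\Re(ZF\cdot\ov Z\rho)}{|Z\rho|^2+\rho}
\]
for real $F$. By (\ref{den}), $R$ maps real elements of $\cS^0_\nu$ into $\cS^0_{\nu-2}$.

For two leaves $L=(D,f)$ and $\wt L=(\wt D,\wt f)$, put $\ell=\wt f-f$ on $D\cap\wt D$. Let $[F]$ be the restriction of $F$ to $\wt L$ minus its restriction to $L$, taken at the same $z$. Thus $\ell=[u]+i[v]$. This function has no zeros, and $|\ell|\approx|[u]|$ because $v$ is Lipschitz.

We shall use the following observation twice. Let $F\in\cS^0_\nu$ be real with $F\doteq0$, and let $\wt L\to L$. Fix a box of $L$ with a bottom, and intersect it with the corresponding box of $\wt L$. On the bottom of the intersection, wherever $\ell\ne0$,
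\begin{equation}\label{bv}
[F]/[u]=RF+o(1)\qquad\text{uniformly.}
\end{equation}
Indeed, $F=\rho h$, where $h$ is smooth up to the bottom on each leaf and $[h]\to0$. At the points in question, $\rho$ vanishes on one of the two leaves. So $[F]=(h+o(1))[\rho]$. Finally, $[\rho]/[u]\to\rho_u$ and $RF\doteq h\rho_u$.

\begin{lemma}\label{first}
$V\in\cS^1_\mu$. The function $\varphi=\arctan v_u$ is harmonic on each leaf, and $\Phi=\varphi-\varphi_g$ satisfies
\begin{equation}\label{Phi}
Z\ov Z\Phi=-\Lambda_b\varphi_g,\qquad \Phi\doteq\psi_0:=\arctan(g_u+RV)-\varphi_g .
\end{equation}
Each leaf carries a positive harmonic function $J$, unique up to a factor, such that $J(1+iv_u)$ is holomorphic. Moreover,
\begin{equation}\label{bu}
b_u=Z\log J=-Z\log(1-iv_u),\qquad |b_u|\le Cd^{\eta-1}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z_0\in D$, and let $\wt L\to L$ with $[u](z_0)\to0$. The functions $\arctan([v]/[u])=\arg(\pm\ell)$ are harmonic and bounded by $\pi/2-c$. Let $\varphi$ be any locally uniform limit on $D$.

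On the bottom of the intersection of two boxes, the zeros of $\ell$ have harmonic measure zero. By (\ref{bv}) applied to $V$, the boundary values there are $\arctan(g_u+RV)+o(1)$. These domains satisfy a uniform exterior disc condition. So $\varphi$ takes the boundary values $\arctan(g_u+RV)$, and $\Phi$ is a bounded solution of (\ref{Phi}).

Such a solution is unique. The difference of two solutions is harmonic, so it is bounded by $\epsilon H_{-1}$ for every $\epsilon>0$, by the maximum principle. Hence the full limit exists, that is, $v_u=\tan\varphi$.

By Lemma \ref{approx}, (\ref{dL}) and Proposition \ref{leafwise}, we have $\Lambda_b\varphi_g\in\cS^0_{\mu-4}$ and $\psi_0\in\cS^0_{\mu-2}$. Comparison with $CH_{\mu-2}+\epsilon H_{-1}$ gives $|\Phi|\le Cd^{\mu-2}$. The Schauder estimates bound the leafwise derivatives of $\Phi$. If leaves converge, any limit of $\Phi$ solves (\ref{Phi}) on the limit leaf, so uniqueness gives continuity on $G$. Thus $\Phi\in\cS^0_{\mu-2}$, and $TV=\tan(\varphi_g+\Phi)-\tan\varphi_g\in\cS^0_{\mu-2}$.

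Since the arguments converge, $\ell/[u](z_0)$ tends locally uniformly to a holomorphic function $J(1+iv_u)$ on $D$, with $J>0$. Then $[b]/[u]=\ell'/(2\Re\ell)$ tends to $ZJ/J$. This gives (\ref{bu}).
\end{proof}

Locally, label the leaves by $t=\Re f(z_0)$. Then $(z,t)$ are $C^1$ coordinates, in which $Z=\p_z$ and $T=J^{-1}\p_t$. It follows that elements of $\cS^1_\nu$ are $C^1$ on $G$, and that on them
\[
TZ=ZT+b_uT .
\]
By induction using (\ref{bu}) and (\ref{ZV}), we obtain:
\begin{equation}\label{calc}
\begin{gathered}
\text{if }V\in\cS^m_\mu,\ m\ge1,\text{ then }b_u\in\cS^{m-1}_{-1},\quad b-b_g\in\cS^m_{\mu-1},\\
\text{and }Z,\ov Z:\cS^j_\nu\to\cS^j_{\nu-1},\quad R:\cS^j_\nu\to\cS^j_{\nu-2}\quad\text{for }j\le m.
\end{gathered}
\end{equation}

For integers $k\ge0$, define
\[
P_kF=J^{-k}Z\ov Z(J^kF)=Z\ov ZF+k(b_u\ov Z+\ov b_uZ)F+k(k-1)|b_u|^2F .
\]
Let $N_k=k(b_{uu}\ov Z+\ov b_{uu}Z)+k(k-1)T|b_u|^2$, so that $N_0=0$. When the terms are defined, the commutation rule gives
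\begin{equation}\label{comm}
P_{k+1}TF=TP_kF-N_kF .
\end{equation}

For a small fixed $\epsilon_2>0$ and two leaves, put
\[
U=\{z\in D\cap\wt D:\ |\ell|<\epsilon_2d^2\}.
\]
Over $U$, the vertical segment between the leaves lies in $G$, because $\rho$ is concave in $u$. The function $d$ varies by a bounded factor on this segment. So (\ref{bu}) gives
\begin{equation}\label{ell}
|\ell'|\le Cd^{\eta-1}|\ell| .
\end{equation}
This remains true where $|\ell|<\epsilon_3d^2$, for a fixed $\epsilon_3$ much larger than $\epsilon_2$.

The next lemma provides a maximum principle for $P_k$. It needs no bound on the length of the thin parts of a leaf.

\begin{lemma}\label{twist}
Let $|\nu|<\kappa$. Let $E=J^k$ on $D$, or $E=J^k|\ell|^\alpha$ on $U$ with $0<\alpha\le1$. On the same set there is a function $H\approx d^\nu$ with
\[
\Delta(EH)\le-Ed^{\nu-2}.
\]
The constants do not depend on the leaves.
\end{lemma}

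\begin{proof}
The functions $J$ and $\log|\ell|$ are harmonic. By (\ref{bu}) and (\ref{ell}),
\begin{equation}\label{slow}
|\nabla\log E|\le Cd^{\eta-1},\qquad |\Delta\log E|\le Cd^{2\eta-2}.
\end{equation}

We claim that, for each $t>0$, the values of $\log E$ on $\{d\ge t\}$ lie in at most $C(t)$ intervals of length one. By Lemma \ref{box}, a point $z_0$ with $d_0=d(z_0)\ge t$ is joined by a segment in $D$ to the center of a disc of radius $cd_0$ in $D$. The segment has length at most a small multiple of $d_0$. If $z_0\in U$, the same segment and a slightly smaller disc serve for $\wt D$, since $\rho$ and $\sigma^*$ differ by $O(\epsilon_2d_0^2)$ on the two leaves. By Gronwall's inequality, (\ref{ell}) remains valid on them. So $\log E$ has bounded oscillation on the segment and the disc. If two such centers are within $ct$ of each other, the values of $\log E$ at them differ by at most $C$. All centers lie in a fixed bounded subset of $\C$, and the claim follows.

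Choose a smooth function $\chi:\R\to[0,C'(t)]$ with $0\le\chi'\le1$, $|\chi''|\le C$, and $\chi'=1$ near these intervals. Put $H=e^{-\chi(\log E)}H_\nu$, so that $EH=e^\omega H_\nu$ with $\omega=\log E-\chi(\log E)$. On $\{d\ge t\}$, the function $\omega$ is locally constant. On $\{d<t\}$, Lemma \ref{H} and (\ref{slow}) give
\[
\Delta(e^\omega H_\nu)\le e^\omega(-c+Ct^\eta)d^{\nu-2},
\]
with $C$ independent of $t$. Fix $t$ small and multiply $H$ by a constant.
\end{proof}

\begin{lemma}\label{step}
Let $F\in\cS^0_\nu$ be real, with $F\doteq0$ and $P_kF\in\cS^1_{\nu-2}$. If $k\ge1$, assume that $b_u\in\cS^1_{-1}$. Let $0<\alpha\le1$ satisfy $|\nu-2\alpha|<\kappa$. Then
\begin{equation}\label{hold}
|[F]|\le C|\ell|^\alpha d^{\nu-2\alpha}\quad\text{on }U .
\end{equation}
If $\alpha=1$, then $F\in\cS^1_\nu$ and $TF\doteq RF$.
\end{lemma}

\begin{proof}
Subtract the equations on the two leaves, and apply the mean value theorem on vertical segments. With $P_k$ taken on $L$, we obtain
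\[
|P_k[F]|\le C|\ell|d^{\nu-4}\le C|\ell|^\alpha d^{\nu-2\alpha-2}.
\]
Let $\rho_-$ be the smaller of the values of $\rho$ on the two leaves. Since $|F|\le C\rho d^{\nu-2}$, we also have
\begin{equation}\label{triv}
|[F]|\le Cd^\nu,\qquad |[F]|\le C(|\ell|+\rho_-)d^{\nu-2}.
\end{equation}

Take $H$ and $H'$ from Lemma \ref{twist}, both with exponent $\nu-2\alpha$, for $E=J^k|\ell|^\alpha$ and $E=J^k$ respectively. For large $C_1$ and any $\epsilon>0$, the function
\[
J^k\big(\pm[F]-C_1|\ell|^\alpha H-\epsilon H'\big)
\]
is subharmonic on $U$. By (\ref{triv}), it is negative where $|\ell|\ge\epsilon_2d^2/2$, where $d$ is small, and where $\rho_-$ is small. So it is negative outside a compact subset of $U$, and hence everywhere. Letting $\epsilon\to0$ proves (\ref{hold}).

Now let $\alpha=1$ and $\wt L\to L$. The quotients $[F]/[u]$ are $O(d^{\nu-2})$. By (\ref{ell}), they satisfy elliptic equations with bounded coefficients and bounded right-hand sides on each fixed box. So a subsequence converges locally in $C^1$ on $D$ to a function $q$. By (\ref{bv}) and the exterior disc condition, $q\doteq RF$. Divide the equation for $[F]$ by $[u](z_0)$ and pass to the limit. Since $[u]/[u](z_0)\to J$, we get $P_k(Jq)=J(TP_kF-N_kF)$. Thus
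\[
P_{k+1}q=TP_kF-N_kF,\qquad q\doteq RF,\qquad q=O(d^{\nu-2}).
\]
This problem has at most one solution on $D$. To see this, apply the maximum principle with the barrier of Lemma \ref{twist} for $E=J^{k+1}$ and an exponent in $(-\kappa,\nu-2)$. Hence $TF$ exists and equals $q$. As in Lemma \ref{first}, the Schauder estimates and uniqueness give $TF\in\cS^0_{\nu-2}$.
\end{proof}

\begin{proposition}\label{ind}
Suppose that $V\in\cS^m_\mu$ with $m\ge1$. Let $0<\alpha\le1$ satisfy $m+\alpha<(\mu+\kappa)/2$. Then
\[
|[T^mV]|\le C|\ell|^\alpha d^{\mu-2m-2\alpha}\quad\text{on }U.
\]
If $\alpha=1$, then $V\in\cS^{m+1}_\mu$.
\end{proposition}

\begin{proof}
For $0\le k\le m-1$, put $F_k=T^k\Phi$ and $\nu_k=\mu-2-2k$. The hypothesis gives $F_k\in\cS^{m-1-k}_{\nu_k}$. We claim that
\begin{equation}\label{claim}
P_kF_k\in\cS^{m-k}_{\nu_k-2},\qquad F_k\doteq\psi_k\quad\text{for some }\psi_k\in\cS^{m-k}_{\nu_k}.
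\end{equation}
For $k=0$, this follows from (\ref{Phi}), (\ref{calc}), (\ref{dL}) and Lemma \ref{approx}.

Suppose that (\ref{claim}) holds for some $k\le m-2$. If $k\ge1$, then $N_kF_k\in\cS^{m-1-k}_{\nu_k-4}$, because $b_{uu}\in\cS^{m-2}_{-3}$. If $k=0$, this term vanishes. So (\ref{comm}) gives the first half of (\ref{claim}) for $k+1$. Lemma \ref{step}, applied to $F_k-\psi_k$, gives the second half with
\[
\psi_{k+1}=T\psi_k+R(F_k-\psi_k)\in\cS^{m-1-k}_{\nu_k-2}.
\]

Finally, apply Lemma \ref{step} to $F_{m-1}-\psi_{m-1}$, with $k=m-1$ and $\nu=\mu-2m$. Its hypotheses hold by (\ref{claim}) and (\ref{calc}), and $-\kappa<\nu-2\alpha<\kappa$ by assumption. The conclusions pass from $T^{m-1}\Phi$ to $T^mV$, since $TV=\tan(\varphi_g+\Phi)-\tan\varphi_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $s=m+\alpha>2$, with $m$ an integer and $0<\alpha<1$. Choose $\mu\in(s,\kappa)$ so that $\mu/2$ is not an integer. By Lemma \ref{first} and Proposition \ref{ind}, $V\in\cS^j_\mu$ for every integer $j<(\mu+\kappa)/2$. Since $\p_z=Z-bT$, the Euclidean derivatives of $V$ of any such order $j$ exist, are continuous on $G$, and are $O(d^{\mu-2j})$.

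The same formula shows that each derivative of $v$ of order $m$ has the form $aT^mv+F$, with $a$ and $F$ in spaces $\cS^1_\nu$. Near a point of $\ov G\setminus K$, the functions $a$ and $F$ are Lipschitz. The function $T^mv$ is Lipschitz along the leaves there, and it is $\alpha$-H\"older on vertical segments by Proposition \ref{ind}.

Two points of $G$ near that point, at distance $r$, can be joined by paths in leaves and one vertical segment, of total length $O(r)$. To do so, first move both points in their leaves, by Lemma \ref{box}, until $\delta\ge Cr$. Then move one of them in its leaf until their $z$-coordinates agree. Hence $v\in C^s(\ov G\setminus K)$.

Now let $j$ be the integer part of $\mu/2$. Since $\kappa>2$, we have $j+1<(\mu+\kappa)/2$. The derivatives of $V$ of orders $j$ and $j+1$ are therefore $O((d^2)^{\mu/2-j})$ and $O((d^2)^{\mu/2-j-1})$. The function $d^2$ is Lipschitz on $\ov G$. Use the second bound for pairs of points at distance less than $cd^2$, and the first for all other pairs. This gives $V\in C^{\mu/2}(\ov G)$.
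\end{proof}

\section{Loss of smoothness at a hyperbolic point, proofs of Theorem \ref{sharp} and Corollary \ref{cor}}

Let $p\in K$ be a hyperbolic point with $\kappa(\lambda(p))=\kappa$. Translate and rotate so that $z(p)=0$ and $B(p)>A(p)$. Define $Q$ by (\ref{Q}) with these constants, and put $t=\rho-Q(z)$. Then $(z,t)$ are smooth coordinates near $p$, in which $G=\{t+Q>0\}$. By (\ref{AB}), $\sigma=\p_zQ+O(|z|^2+|t|)$. With Proposition \ref{leafwise}, this gives
\begin{equation}\label{t}
d^2\approx|z|^2+|t|,\qquad |Zt|\le Cd^{1+\eta}
\end{equation}
on $G$ near $p$. In particular, $p$ is isolated in $K$.

Fix $\gamma_0>\kappa$, and consider the sectors
\[
\Sigma^\pm=\{0<|z|<r_0,\ |\arg(\pm z)|<\pi/2\gamma_0\}.
\]
We have $Q\ge c|z|^2$ on them. For small $\tau>0$, let $L_\tau$ be the leaf through $z=0$, $t=\tau$. Integrating (\ref{t}) along rays, we find
\begin{equation}\label{ray}
t=\tau+O\big((|z|^2+\tau)^{1+\eta/2}\big)
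\end{equation}
for as long as the ray stays in the leaf. So, if $r_0$ is small, the domain of $L_\tau$ contains $\Sigma^+\cup\Sigma^-\cup\{|z|<c\sqrt\tau\}$.

By (\ref{bu}), $|b_u|\le C|x|^{\eta-1}$ over the real axis, and this bound is integrable. By Gronwall's inequality, the vertical distance between two leaves near $p$ changes by a bounded factor along the real axis. Consequently, as $\tau\to0$, the leaves $L_\tau$ converge over $\Sigma^\pm$ to leaves $L^\pm$. These are the only leaves that tend to $p$ over the positive and the negative half-axis, respectively. Their vertical distance from $L_\tau$ over these half-axes is $\approx\tau$.

\begin{lemma}\label{sep}
$L^+\ne L^-$.
\end{lemma}

\begin{proof}
Suppose that they are one leaf, with domain $D$. Then $0\notin D$. Join $r_0/2$ to $-r_0/2$ by a path in $D$, and close it up by the real segment. For small $\tau$, the leaf $L_\tau$ follows $L^+$ along this path, so its domain contains the closed curve.

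Near $0$, the curve consists of the real segment only, traversed once. It therefore has non-zero winding number about all points of the upper or the lower half of a fixed small disc. The domain of $L_\tau$ is simply connected, so it contains that half-disc. But by (\ref{ray}), $\rho=t+Q$ reaches zero along the imaginary axis at $|y|\approx\sqrt\tau$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
{\bf Step 1: the perturbation.} The leaf $L^-$ is a closed connected surface in the simply connected domain $G$. It divides $G$ into two components $G^\pm$, each a union of leaves. Let $G^+$ be the one that contains the $L_\tau$. By Lemma \ref{sep}, $L^+\subset G^+$.

Follow $L^+$ from the positive axis along a small circle $|z|=r$. By (\ref{t}), it reaches $\p G$ at a point $q\notin K$. Near $q$, the function $b$ is $C^1$ up to the boundary, by Theorem \ref{main}. By Lemma \ref{box}, every point of $G$ close to $q$ is therefore joined in its leaf to a point close to a fixed interior point of $L^+$. So $q$ is not in the closure of $G^-$.

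Choose $h\ge0$ with $h(q)>0$ and support disjoint from $K\cup\ov{G^-}$. For small $\epsilon$, the data $g+\epsilon h$ have the same $K$ and the same germ along $K$. The discussion above thus applies to each $v_\epsilon$. The leaves in $G^-\cup L^-$ remain attached to the perturbed surface, so they lie in its hull. Hence $v_\epsilon=v_0$ on $G^-\cup L^-$.

Fix $0\le\epsilon<\epsilon'$, and put $\Psi=v_{\epsilon'}-v_\epsilon$. By Lemma \ref{lip}(a), $\Psi\ge0$. Moreover, $\Psi=0$ on $G^-$. It suffices to prove that, for $s>\kappa$, the function $\Psi$ is neither in $C^s(G)$ nor in $C^{s/2}(\ov G)$. Each of these two kinds of regularity then holds for at most one value of the parameter.

\medskip
{\bf Step 2: an equation for $\Psi$.} Let $b,b'$ be the slopes for $v_\epsilon,v_{\epsilon'}$, and let $L'_\tau,L'^\pm$ be the leaves of $v_{\epsilon'}$ defined above. Note that $L'^-=L^-$. Since $v_\epsilon\in C^2(G)$, formulas (\ref{ZV}) and (\ref{dL}) apply on the leaves of $v_{\epsilon'}$, with $v_\epsilon$ in place of $g$. We have $\cL v_\epsilon=0$ and $|b'-b|\le Cd$. Also $v_\epsilon-g\in\cS^2_\mu$ near $K$, and the corresponding derivatives are bounded away from $K$. These formulas therefore give
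\begin{equation}\label{Psi}
\Delta\Psi+\beta\cdot\nabla\Psi=0,\qquad|\beta|\le Cd^{\eta-1}.
\end{equation}

We claim that $\Psi>0$ on $L'^+$. Otherwise $\Psi\equiv0$ there, by the strong maximum principle, and the boundary of $L'^+$ lies in $\{h=0\}$. Then $L'^+$ is attached to the unperturbed surface, so it is a leaf of $v_0$. It tends to $p$ over the positive axis, so it is $L^+$. This contradicts $h(q)>0$.

\medskip
{\bf Step 3: passing through the neck.} Given $s>\kappa$, choose $\kappa<\gamma_0<\gamma_1<\gamma<s$ and $0<a<1$ with $(1+a)\gamma_1^2<\gamma^2$. In polar coordinates $(r,\vartheta)$ about either half-axis, put
\[
Y_\pm=r^{\pm\gamma}(\cos\gamma_1\vartheta)^{1+a},\qquad|\vartheta|<\pi/2\gamma_1 .
\]
Direct computation gives
\[
\Delta Y_\pm\ge cr^{\pm\gamma-2}(\cos\gamma_1\vartheta)^{a-1},\qquad|\nabla Y_\pm|\le Cr^{\pm\gamma-1}.
\]
So $Y_\pm$ are subsolutions of (\ref{Psi}) if $r_0$ is small.

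We work on $L'_\tau$, with $\tau$ small. By Step 2, $\Psi\ge c$ on the arc $r=r_0/2$ of the smaller right sector, uniformly in $\tau$. Hence $\Psi\ge cY_+$ on that sector for $r<r_0/2$. Harnack's inequality in the disc $|z|<c\sqrt\tau$ then gives
\begin{equation}\label{low1}
\Psi\ge c\tau^{\gamma/2}\quad\text{for }|z|\le r_1,
\end{equation}
where $r_1\approx\sqrt\tau$. On the left sector, for $r_1<r<3r_0/4$, compare $\Psi$ with
\[
c\tau^{\gamma/2}r_1^\gamma\big(Y_--(3r_0/4)^{-\gamma}\big).
\]
This yields
\begin{equation}\label{low2}
\Psi\ge c\tau^\gamma\quad\text{at }z=-r_0/2 .
\end{equation}

The point in (\ref{low2}) is within $C\tau$ of a fixed interior point of $L^-$, which lies in the closure of $G^-$. Since $\Psi=0$ on $G^-$, the assumption $\Psi\in C^s(G)$ would give $\Psi\le C\tau^s$ at the point in (\ref{low2}). This is impossible because $s>\gamma$.

Similarly, $p$ lies in the closure of $G^-$. The assumption $\Psi\in C^{s/2}(\ov G)$ would give $\Psi\le C\tau^{s/2}$ at $z=0$, $t=\tau$, contradicting (\ref{low1}).
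\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part (a) follows from Theorems \ref{main} and \ref{sharp}.

For (b), let $G=\{|z|^2+u^2<1\}$ and $g=\Im(az^2)$, with $a>1/2$. In the coordinates $(z,w-az^2)$, the surface $M$ lies in $\C\times\R$. Its complex tangents are thus the critical points of $u-a\Re z^2$ on the sphere. Four of them are non-degenerate extrema, and so are elliptic. The other two are the poles. At the south pole,
\[
2(u-a\Re z^2+1)=|z|^2-a(z^2+\ov z^2)+O(|z|^4),
\]
so $\lambda=a$; the north pole is symmetric. Hence $\kappa=\pi/\arccos(1/2a)$, which takes every value in $(2,\infty)$. Now apply the two theorems to $g+\epsilon h$.
\end{proof}

\end{document}
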